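\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs,enumerate}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\Aff}{\mathbb A}
\newcommand{\Kbar}{\overline K}\newcommand{\Bbar}{\overline B}\newcommand{\Ubar}{\overline U}
\newcommand{\calX}{\mathcal X}\newcommand{\calA}{\mathcal A}
\newcommand{\VV}{\mathscr V}\newcommand{\WW}{\mathscr W}\newcommand{\TT}{\mathscr T}
\newcommand{\FF}{\mathscr F}\newcommand{\UU}{\mathscr U}\newcommand{\BB}{\mathscr B}
\newcommand{\DD}{\mathscr D}\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Lie}{Lie}
\newcommand{\jump}{\mathrm{jumping}}
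\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{setup}[equation]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{N\'eron--Severi jumping loci over bases of higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cadoret and Tamagawa showed that in a one-parameter family of varieties over a number field, the Picard number jumps at only finitely many points of bounded degree. Over a base of any dimension, such points are conjectured not to be Zariski dense. We prove this when the divisor of type~III degenerations is big. The result follows from a height inequality for $\ell$-adic local systems with semisimple monodromy: points of bounded degree carrying a suitable Tate tensor have negligible height with respect to a divisor of unipotent degeneration. The proof shows that these points become almost integral on level covers, and then applies the subspace theorem. We also obtain an open image theorem for abelian schemes over bases of any dimension, and non-density results for toric points and for ranks of quadratic twists.
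\end{abstract}

\maketitle

\section{Introduction}

\subsection{The jumping locus}

Let $K$ be a number field and $B$ a smooth geometrically connected $K$-variety. Let $f\colon\calX\to B$ be smooth and projective with geometrically connected fibers. Write $\rho$ for the geometric Picard number and $\eta$ for the generic point of $B$, and put
\[
B_\jump:=\{b\in B(\Kbar):\rho(\calX_b)>\rho(\calX_\eta)\},\qquad
B^{\le d}:=\{b\in B(\Kbar):[K(b):K]\le d\}.
\]
Andr\'e \cite{An96} proved that $B_\jump\ne B(\Kbar)$. Maulik and Poonen \cite{MP} proved that the jumping locus is nowhere $p$-adically dense where the family has good reduction. It is nevertheless often Zariski dense, and one expects that only points of unbounded degree can account for this. When $B$ is a curve, $B_\jump\cap B^{\le d}$ is finite by the open image theorem of Cadoret and Tamagawa \cite{CT}. In general, a conjecture of Cadoret on $\ell$-adic local systems \cite{Ca} predicts that $B_\jump\cap B^{\le d}$ is not Zariski dense.

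We prove this prediction, in every dimension, for families that degenerate enough. Fix a smooth projective compactification $\Bbar$ whose boundary has strict normal crossings. Call a set of geometric boundary components \emph{big} if its sum is a big divisor. Let $G$ be the connected algebraic monodromy group of $H^2(\calX_b(\C),\Q)$. A power of the monodromy around a boundary component $D$ is unipotent; let $N$ be its logarithm. We say that $D$ has \emph{type~III} if $N^2$ is nonzero on every nontrivial irreducible $G$-submodule. When there is only one such submodule, this means $N^2\neq0$, as for K3 surfaces.

\begin{theorem}\label{T:picard}
If the set of boundary components of type~III is big, then $B_\jump\cap B^{\le d}$ is not Zariski dense in $B$, for every $d$.
\end{theorem}

\begin{corollary}\label{C:surface}
If in addition $\dim B=2$, then for each $d$ the geometric N\'eron--Severi groups of the fibers over $B^{\le d}$, with their intersection products, fall into finitely many isomorphism classes.
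\end{corollary}

Here is a concrete case, in which the base is an affine space of arbitrary dimension.

\begin{theorem}\label{T:twists}
Let $E$ be an elliptic curve over $K(t)$ having at least $2k-1$ geometric fibers of Kodaira type $\mathrm I_n^*$, with $n\ge1$, above $\Aff^1$. Identify $\Aff^k$ with the space of monic polynomials $g(t)$ of degree $k$. For every $d$, the set of $g\in(\Aff^k)^{\le d}$ whose quadratic twist $E^g$ has positive rank over $\Kbar(t)$ is not Zariski dense.
\end{theorem}

\begin{remark}
The proof in \cite{CT} applies Faltings's theorems to level covers of $B$. In higher dimension the same strategy needs the Bombieri--Lang conjecture \cite{Ca}. We know of no earlier unconditional results of the above kind for $\dim B\ge2$, apart from those that reduce to curves or to finiteness theorems specific to abelian varieties and Shimura varieties. We do not prove Cadoret's conjecture in full; Section~\ref{S:limits} describes what is left out.
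\end{remark}

\subsection{The Diophantine approach}

Behind Theorem~\ref{T:picard} is an inequality that needs no bigness hypothesis.

\begin{setup}\label{setup}
Let $B\subseteq\Bbar$ be as above and let $\ell$ be a prime. Let $\VV$ be a lisse $\Q_\ell$-sheaf on $B$ that extends to a model of $B$ over some ring of $S$-integers of $K$. Let $G$ be the identity component of the Zariski closure of its geometric monodromy group. Assume that $G$ is semisimple, and let $\g\subseteq\End\VV$ be the lisse sheaf with stalk $\Lie G$.
\end{setup}

These conditions hold for $R^if_*\Q_\ell(r)$ by \cite[4.2]{De71}. A boundary component $D$ gives nilpotent \emph{monodromy logarithms} $N\in\g_b$, which are permuted by the monodromy group.

\begin{definition}\label{D:special}
Let $j\ge1$. A point $b\in B(\Kbar)$ is \emph{$D$-special of degree $j$} if there is a homogeneous polynomial $P$ of degree $j$ on $\g_b$ such that
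\begin{enumerate}[\upshape(i)]
\item an open subgroup of $\Gal(\Kbar/K(b))$ fixes $P$, and
\item for each monodromy logarithm $N$ around $D$, the polynomial $P$ is not identically zero on the $G$-conjugacy class of $N$.
\end{enumerate}
An irreducible subvariety $Y\subseteq B_{\Kbar}$ has \emph{full monodromy} if the connected algebraic monodromy group of $\VV$ on its smooth locus is $G$.
\end{definition}

A $G$-invariant polynomial of positive degree vanishes on nilpotent elements. So $P$ is a Tate tensor at $b$ that does not come from the generic fiber.

\begin{theorem}\label{T:height}
Assume Setup~\ref{setup}. Fix a boundary component $D$, an ample divisor $A$ on $\Bbar$, integers $d,j\ge1$, and $\epsilon>0$. Let $Y$ be a subvariety with full monodromy, for example $B$. Then there is a proper closed subset $Y'\subset Y$ such that
\[
h_D(b)\le\epsilon\,h_A(b)
\]
for every $b\in B^{\le d}$ that lies on $Y\setminus Y'$ and is $D$-special of degree $j$.
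\end{theorem}

\begin{corollary}\label{C:big}
Assume Setup~\ref{setup}. Let $\Xi$ be the set of $b\in B^{\le d}$ that are $D$-special of degree $j$ for a big set of components $D$. Then $\Xi$ is not Zariski dense. More precisely, there is a proper closed subset of $B$, independent of $d$ and $j$, containing every irreducible component of $\overline\Xi$ that has full monodromy.
\end{corollary}

The idea is as follows. The tensor $P$ lifts $b$ to every level of a tower of covers, without enlarging its field of definition. Above $D$, the value $P(N)$ is a locally constant function with values in $\Z/\ell^n(-j)$, and it cuts the preimage of $D$ into many small disjoint pieces. Since Frobenius has no invariants on $\Z_\ell(-j)$, the lift of $b$ can reduce only into the piece where $P(N)=0$. Thus a point that was merely rational becomes integral with respect to almost all of the preimage of $D$, and Schmidt's subspace theorem applies.

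\begin{remark}
Both halves of the argument have precedents. Andr\'e \cite[Ch.~X]{An89} used the incompatibility of extra endomorphisms with toric reduction to bound heights on curves by $G$-functions; see also Daw and Orr \cite{DO}. Recent work of OpenAI \cite{OAI} and Papas \cite{Pa}, again on curves, uses Frobenius to obtain conditions independent of the place, and \cite{OAI} uses level structures to exclude proximity. The application of the subspace theorem to integral points is due to Corvaja and Zannier \cite{CZ}, and was developed in higher dimension by Levin \cite{Le} and Ru and Vojta \cite{RV}, among others. Covers that split the boundary are used for integral points in \cite{Fa02} and \cite{AM}. What is new here is the passage from Tate tensors to integrality along a divisor, including at its crossings with the rest of the boundary, and the uniformity in the tensor.
\end{remark}

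\subsection{Applications to abelian varieties and toric points}

For an abelian scheme, the \emph{toric rank} of a boundary component is the rank of $N$.

\begin{theorem}\label{T:abelian}
Let $\calA\to B$ be a polarized abelian scheme of relative dimension $g$ whose geometric monodromy is Zariski dense in $\Sp_{2g}$. Fix $d$ and $\ell$.
\begin{enumerate}[\upshape(a)]
\item If the components of toric rank at least $2$ form a big set, then for all $b\in B^{\le d}$ outside a proper closed subset, the $\ell$-adic Galois image of $\calA_b$ is open in $\GSp_{2g}(\Q_\ell)$.
\item If the components of toric rank at least $1$ form a big set, then for all $b\in B^{\le d}$ outside a proper closed subset, $\End(\calA_{b,\Kbar})\otimes\Q$ is a product of totally real fields.
\end{enumerate}
\end{theorem}

Part (a) is the full non-density statement of Cadoret's conjecture for these families.

\begin{proposition}\label{P:examples}
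\hfill
\begin{enumerate}[\upshape(a)]
\item Let $q\in K[t]$ be separable of degree at least $2k-1$, with $q(0)q(1)\ne0$. Theorem~\ref{T:abelian}(a) applies to the Jacobians of the $k$-parameter family
\[y^2=(x-1)\,q(x^2)\,(x^2-a_1)\cdots(x^2-a_k).\]
\item Theorem~\ref{T:abelian}(b) applies to the Jacobians of a general net of plane curves of any degree $m\ge4$.
\end{enumerate}
\end{proposition}

Call $b$ \emph{toric} if the Zariski closure of the Galois image on $\VV_b$ has a torus as its identity component. These are the $\ell$-adic analogues of CM points; Cadoret and Stix \cite{CS} have also studied their sparsity.

\begin{theorem}\label{T:toric}
Assume Setup~\ref{setup}. If the boundary components with infinite local monodromy form a big set, then the toric points in $B^{\le d}$ are not Zariski dense.
\end{theorem}

\subsection{Outline of the article}

Section~\ref{S:notation} fixes notation. Section~\ref{S:monodromy} packages the polynomials $P$ into a lisse sheaf, and Section~\ref{S:covers} studies its level covers. Section~\ref{S:proof} proves Theorem~\ref{T:height}, and Section~\ref{S:applications} deduces the non-density theorems. The examples are treated in Section~\ref{S:examples}, and the limits of the method in Section~\ref{S:limits}.

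\section{Notation}\label{S:notation}

Fix $\Kbar\subset\C$, and use this to trivialize $\Z_\ell(1)$ over $\Kbar$. Replacing $K$ by a finite extension does not increase degrees of points, and we do so freely. In particular, the boundary components will be defined over $K$.

Heights $h_D$ are absolute and logarithmic. Each place $v$ of a number field is extended to $\Kbar$, and Weil functions $\lambda_{D,v}$ are normalized so that $h_D=\sum_v\lambda_{D,v}$ on rational points. For a linear form $s$ on projective space, $\lambda_{s,v}(z)=\log(\max_i|z_i|_v/|s(z)|_v)$, which is bounded below. Constants in $O(1)$ are independent of the varying point. We use the subspace theorem in the following form.

\begin{theorem}[{\cite[Theorem 7.2.2]{BG}}]\label{T:subspace}
Let $S$ be a finite set of places of a number field $K'$. For each $v\in S$, let $s_{v,1},\dots,s_{v,R}$ be a basis of the linear forms on $\PP^{R-1}_{K'}$. Then
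\[
\sum_{v\in S}\sum_{a=1}^R\lambda_{s_{v,a},v}(z)\le(R+1)h(z)+O(1)
\]
for all $z\in\PP^{R-1}(K')$ outside a finite union of hyperplanes.
\end{theorem}

\section{Basic facts on local monodromy}\label{S:monodromy}

Assume Setup~\ref{setup}, and fix $D$ and $j$. Choose a finite set of places $\Sigma$, containing the archimedean ones and those above $\ell$, with the following properties. The variety $\Bbar$ has a smooth projective model $\overline\BB$ over $\mathcal O_{K,\Sigma}$. The boundary extends to a relative strict normal crossings divisor, with complement $\BB$. A lattice $\VV_0\subset\VV$ extends to a lisse sheaf on $\BB$. Let $\DD$ be the closure of $D$. We write $\iota$ for the inclusion of any of our open schemes in its compactification.

\subsection{The monodromy logarithm}

\begin{lemma}\label{L:N}
A positive multiple of the monodromy logarithm around $D$ defines a compatible system of morphisms of sheaves on $\DD$,
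\[
N\colon\Z/\ell^n(1)\longrightarrow\bigl(\iota_*\End(\VV_0/\ell^n)\bigr)\big|_\DD .
\]
The logarithms lie in $\g$ and are nilpotent.
\end{lemma}

\begin{proof}
The generic points of the boundary have characteristic $0$, so $\VV_0/\ell^n$ is tame. Let $t_1\cdots t_r=0$ be a local equation of the boundary near a point of $\DD$, with $t_1$ defining $\DD$. By Abhyankar's lemma \cite[XIII.5]{SGA1}, \'etale locally the sheaf is trivialized by adjoining $m$th roots of the $t_i$, for some invertible $m$. The group $\mu_m^r$ of this cover is abelian, so its first factor acts by automorphisms of the sheaf. The resulting action of $\Z_\ell(1)$ does not depend on the choices, and hence glues along $\DD$. Let $m_0$ be the order of $\GL(V_0/\ell^2)$, where $V_0$ is a stalk, and put $N(\sigma)=\log(\sigma^{m_0})$.

These elements lie in the Lie algebra of the geometric monodromy group. They are nilpotent by Grothendieck's argument: $N$ is conjugate to its multiples by values of the cyclotomic character.
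\end{proof}

\subsection{A sheaf of polynomials}

After enlarging $K$, choose a finite \'etale cover $\UU\to\BB$ that trivializes $\VV_0/\ell^2$ and has geometrically connected generic fiber $U$. Let $\overline\UU$ be the normalization of $\overline\BB$ in $\UU$, with generic fiber $\Ubar$. Let $\Gamma$ be the geometric monodromy group of $\VV$ on $U$, a compact $\ell$-adic Lie group.

\begin{lemma}\label{L:neat}
The Zariski closure of $\Gamma$ is $G$. For $x\in U(\Kbar)$, a vector in a subquotient of a tensor construction on $\VV_x$ that is fixed by an open subgroup of $\Gal(\Kbar/K(x))$ is fixed by the whole group.
\end{lemma}

\begin{proof}
If $\sigma\equiv1\pmod{\ell^2}$, then a polynomial in the entries of $\sigma^t$ is a convergent power series in $t\in\Z_\ell$. It vanishes identically if it has infinitely many zeros. So $\sigma$ lies in the Zariski closure of the group generated by $\sigma^m$, for every $m\ge1$. Both claims follow.
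\end{proof}

Let $\Delta$ be a geometrically connected component of the pullback of $D$ to $\Ubar$, viewed as a Cartier divisor. Enlarge $K$ and $\Sigma$ so that $\Delta$ has a $K$-point and extends to a flat, open and closed part $\widetilde\Delta$ of the pullback of $\DD$. Since $\Ubar$ is normal and $\Delta(\C)$ is connected, the germs of $N$ at the points of $\Delta(\C)$, transported to a base point of $U(\C)$, lie in a single $\Gamma$-orbit $\mathcal N$. Let $T\subseteq\End(V_0)^{\otimes j}$ be the saturation of the span of $\{N^{\otimes j}:N\in\mathcal N\}$.

\begin{lemma}\label{L:T}
The lattice $T$ is the stalk of a lisse subsheaf $\TT\subseteq\End(\VV_0)^{\otimes j}$ on $\UU$, and $N^{\otimes j}$ defines compatible morphisms $\Z/\ell^n(j)\to(\iota_*(\TT/\ell^n))|_{\widetilde\Delta}$.
\end{lemma}

\begin{proof}
The lattice is stable under $\Gamma$. Consider the preimage of $U$ in the henselization of $\Ubar$ at a $K$-point of $\Delta$. By normality its fundamental group surjects onto $\Gal(\Kbar/K)$, and it acts on the germ of $N$ by the cyclotomic character. So $T$ is stable under $\pi_1(U)$, which surjects onto $\pi_1(\UU)$.

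The second claim holds along $\Delta$ by the definition of $T$. By normality, a germ of $\iota_*$ of a locally constant sheaf lies in $\iota_*$ of a locally constant subsheaf as soon as one of its generizations does. Every point of $\widetilde\Delta$ has a generization in $\Delta$.
\end{proof}

Let $\WW$ be the dual of $\TT$, with stalk $W$. Its elements are the homogeneous polynomials of degree $j$, restricted to $\mathcal N$; we write $w(N)$ for the value of $w$ on $N^{\otimes j}$. A vector is \emph{primitive} if it is nonzero modulo $\ell$.

\section{Level covers}\label{S:covers}

\subsection{Goal of this section}

We show that Galois invariant vectors of $\WW$ give integral points on covers, and that these covers cut $\Delta$ into small pieces. Let $\UU_n\to\UU$ be the finite \'etale scheme of primitive sections of $\WW/\ell^n$. Let $\pi_n\colon\overline\UU_n\to\overline\UU$ be the normalization of $\overline\UU$ in $\UU_n$. The generic fibers $U_n\subseteq\Ubar_n$ need not be connected.

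\subsection{Integrality}

Pair the tautological section of $\WW/\ell^n$ on $\UU_n$ with $N^{\otimes j}$. This gives a section of $\iota_*\Z/\ell^n(-j)$ over $\pi_n^{-1}(\widetilde\Delta)$. Since $\overline\UU_n$ is normal, that sheaf is $\Z/\ell^n(-j)$, so we obtain
\[
\varphi_n\in H^0\bigl(\pi_n^{-1}(\widetilde\Delta),\,\Z/\ell^n(-j)\bigr),
\]
compatibly with $n$. Over $\Kbar$ this is a locally constant function, so
\begin{equation}\label{E:split}
\pi_n^*\Delta=\sum_{c\in\Z/\ell^n}\Delta_{n,c},
\end{equation}
where the $\Delta_{n,c}=\{\varphi_n=c\}$ are pairwise disjoint effective Cartier divisors, possibly empty. Concretely, near a point of $\Delta(\C)$, the sheet of $U_n$ labeled by $w$ approaches $\Delta_{n,w(N)}$. The divisors $\Delta_{n,0}$ and $\Delta_n':=\sum_{c\ne0}\Delta_{n,c}$ are defined over $K$. The latter extends to the part $\widetilde\Delta_n'$ of $\pi_n^*\widetilde\Delta$ on which $\varphi_n\neq0$.

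\begin{proposition}\label{P:integral}
Let $x\in U(\Kbar)$, and let $w\in\WW_x$ be primitive and fixed by $\Gal(\Kbar/K(x))$. Let $x_n\in U_n(K(x))$ be the point given by $w\bmod\ell^n$. If $v$ is a place of $K(x)$ not above $\Sigma$, then the reduction of $x_n$ at $v$ does not lie on $\widetilde\Delta_n'$.
\end{proposition}

\begin{proof}
Let $k_v$ be the residue field. By properness the $x_n$ have reductions in $\overline\UU_n(k_v)$, compatible as $n$ varies. We may assume that the reduction of $x$ lies on $\widetilde\Delta$. Then the values of the $\varphi_n$ at these reductions form an element of $H^0(k_v,\Z_\ell(-j))$. This group is zero, because Frobenius acts as $(\#k_v)^{\pm j}\ne1$.
\end{proof}

The proof does not depend on which other boundary components pass through the reduction of $x$.

\subsection{The pieces are small}

Let $\Gamma'\subseteq\Gamma$ be a closed subgroup, with Haar probability measure $\mu$. Put
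\[
\delta_n(\Gamma'):=\sup_{w,N,c}\ \mu\{\sigma\in\Gamma':(\sigma w)(N)\equiv c\pmod{\ell^n}\},
\]
where $w$ runs over the primitive vectors of $W$, $N$ over $\mathcal N$, and $c$ over $\Z_\ell$.

\begin{lemma}\label{L:small}
If $\Gamma'$ is Zariski dense in $G$, then $\delta_n(\Gamma')\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
The sequence is nonincreasing. Suppose that it stays above some $\delta>0$, and choose $(w_n,N_n,c_n)$ giving measure greater than $\delta$ at level $n$. By compactness, a subsequence converges to some $(w,N,c)$, with $w$ primitive. The congruence $(\sigma w)(N)\equiv c\pmod{\ell^m}$ then holds on a set of measure at least $\delta$ for every $m$. Hence the regular function $\psi(\sigma)=(\sigma w)(N)$ on $G$ takes the value $c$ on a subset of $\Gamma'$ of positive measure.

The function $\psi$ is nonzero, since the conjugates of $N^{\otimes j}$ span $T\otimes\Q_\ell$. It is nonconstant, since by Jacobson--Morozov the conjugacy class of $N$ has $0$ in its closure, and $w(0)=0$. As $G$ is connected, every nonempty open subset of $\Gamma'$ is Zariski dense in $G$. So $\psi-c$ is an analytic function on $\Gamma'$ that vanishes on no nonempty open set. Its zero set has measure $0$, a contradiction.
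\end{proof}

\section{Proof of Theorem~\ref{T:height}}\label{S:proof}

If $G$ is trivial there are no special points, so assume it is not. Then subvarieties with full monodromy have positive dimension. The main step is the following.

\begin{proposition}\label{P:main}
Let $A$ be ample on $\Ubar$, let $\epsilon>0$, and let $Y_0\subseteq U_{\Kbar}$ have full monodromy. Let $\Xi$ be the set of $x\in U^{\le d}$ on $Y_0$ such that $\WW_x$ has a nonzero $\Gal(\Kbar/K(x))$-invariant vector and $h_\Delta(x)>\epsilon h_A(x)$. Then $\Xi$ is not Zariski dense in $Y_0$.
\end{proposition}

Suppose that $\Xi$ is dense. We may assume that $Y_0$ is defined over $K$, that all $x\in\Xi$ have the same degree $e$, and, after rescaling $\epsilon$, that $A$ is very ample. Choose $\beta\ge1$ such that $\beta A+\Delta$ is very ample, and fix an integer $\tau>5e/\epsilon$.

\subsection{The variety of conjugates}

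For each $x\in\Xi$, list its $K$-conjugates as $t(x)=(x_1,\dots,x_e)$, with $x_1=x$. Let $Y\subseteq\Ubar{}^e_{\Kbar}$ be an irreducible component of the closure of these tuples whose first projection is $\overline{Y_0}$. Keep only those $x$ with $t(x)\in Y$; their tuples are still dense in $Y$. Put $k=\dim Y\ge1$.

Every projection $p_i$ maps $Y$ onto $\overline{Y_0}$. Otherwise the union of the $K$-conjugates of $p_i(Y)$ would be a proper closed subset of $\overline{Y_0}$ containing all the $x_1$. Let $Y^\circ$ be the smooth locus of $Y\cap U^e$, and let $\Gamma_i\subseteq\Gamma$ be the geometric monodromy group of $p_i^*\VV$ on $Y^\circ$. For a dominant morphism of smooth varieties, the image of the fundamental group has finite index. So each $\Gamma_i$ is Zariski dense in $G$, and $\delta_n:=\max_i\delta_n(\Gamma_i)$ tends to $0$ by Lemma~\ref{L:small}.

On $Y$, put $L=\sum_ip_i^*A$ and $F_i=p_i^*\Delta$. Now fix $n$ so large that
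\begin{equation}\label{E:n}
\frac{e\,\tau(1+\tau\beta)^{k-1}}{(k-1)!}\,\delta_n\max_i(L^{k-1}\cdot F_i)<\frac{(L^k)}{2\,e!\,k!}.
\end{equation}
It matters that $n$ is chosen after $Y$.

Choose a primitive invariant vector for each $x$, and let $\tilde x\in U_n(K(x))$ be the resulting lift. Its conjugates form a tuple $\tilde t(x)=(\tilde x_1,\dots,\tilde x_e)$ above $t(x)$. The preimage of $Y^\circ$ in $U_n^e$ is finite \'etale over $Y^\circ$, and the tuples $\tilde t(x)$ are dense in one of its connected components. Let $Y_n\subseteq(\Ubar_n^e)_{\Kbar}$ be the closure of that component, and let $M$ be the degree of the finite morphism $Y_n\to Y$. Again keep only those $x$ whose tuple lies on $Y_n$. We also write $L$ and $F_i$ for their pullbacks to $Y_n$.

Let $Z$ be the image of $Y_n$ in $\Sym^e\Ubar_n$. The image $z(x)$ of $\tilde t(x)$ is a $K$-point of $\Sym^e\Ubar_n$, and these points are dense in $Z$. The line bundle of $L$ descends to an ample line bundle $L_Z$ on $Z$, and
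\begin{equation}\label{E:Z}
h_{L_Z}(z(x))=e\,h_A(x)+O(1),\qquad (L_Z^k)\ge M(L^k)/e!.
\end{equation}

\subsection{Sections vanishing on one piece}

Let $E_{i,c}$ be the pullback of $\Delta_{n,c}$ to $Y_n$ by the $i$th projection. By \eqref{E:split} it is an open and closed part of $F_i$.

\begin{lemma}\label{L:degree}
We have $(L^{k-1}\cdot E_{i,c})_{Y_n}\le\delta_nM\,(L^{k-1}\cdot F_i)_Y$.
\end{lemma}

\begin{proof}
We may compute on the normalizations. Let $F'$ be a prime divisor occurring in $F_i$, and let $y\in Y^\circ(\C)$ be near a general point of $F'$. The multiplicity of $F'$ in the pushforward of $E_{i,c}$ is its multiplicity in $F_i$, times the number of points of $Y_n$ above $y$ whose sheets approach $E_{i,c}$.

The $M$ points above $y$ are tuples $(w_1,\dots,w_e)$ of primitive vectors modulo $\ell^n$, and they form one orbit under $\pi_1(Y^\circ(\C),y)$. The sheet approaches $E_{i,c}$ exactly when $w_i(N)=c$, where $N\in\mathcal N$ is the logarithm near $p_i(F')$. Projection to the $i$th coordinate maps the orbit onto a $\Gamma_i$-orbit, with fibers of equal size. So the proportion of such sheets is at most $\delta_n$. Now use the projection formula and the ampleness of $L$.
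\end{proof}

For $\mathbf c=(c_1,\dots,c_e)\in(\Z/\ell^n)^e$, let $H_{\mathbf c}\subseteq H^0(Z,mL_Z)$ consist of the sections whose pullback to $Y_n$ lies in $H^0(Y_n,mL-\tau mE_{i,c_i})$ for every $i$. Put $R=h^0(Z,mL_Z)$.

\begin{lemma}\label{L:sections}
For large $m$, we have $\dim H_{\mathbf c}\ge R/2$ for all $\mathbf c$.
\end{lemma}

\begin{proof}
Write $E=E_{i,c_i}$. Since $E$ is open and closed in $F_i$, we have $\mathcal O_E(E)\simeq\mathcal O_E(F_i)$. Filtering by order of vanishing, the $i$th condition has codimension at most
\[
\sum_{0\le a<\tau m}h^0(E,\,mL-aF_i).
\]
Both $L$ and $\beta L+F_i$ are globally generated, so they have sections that are nonzerodivisors on $E$. Multiplying by powers of these shows that each term is at most
\[
h^0\bigl(E,(1+\tau\beta)mL\bigr)=\frac{(1+\tau\beta)^{k-1}(L^{k-1}\cdot E)}{(k-1)!}\,m^{k-1}+o(m^{k-1}).
\]
By Lemma~\ref{L:degree}, the codimension of $H_{\mathbf c}$ is therefore at most $Mm^k$ times the left side of \eqref{E:n}, plus $o(m^k)$. By \eqref{E:Z}, $R/2$ is at least $Mm^k$ times the right side of \eqref{E:n}, plus $o(m^k)$.
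\end{proof}

Fix such an $m$, with $mL_Z$ very ample, and embed $Z$ in $\PP^{R-1}$ by the complete linear system. For each $\mathbf c$ choose a basis of $H^0(Z,mL_Z)$ with at least half of its members in $H_{\mathbf c}$. Let $K'\supseteq K$ be a number field over which $Y_n$, $Z$, the $\Delta_{n,c}$ and these bases are defined. Let $S$ be the set of places of $K'$ above $\Sigma$.

\subsection{End of the proof}

\begin{proof}[Proof of Proposition~\ref{P:main}]
We bound the two parts of $\pi_n^*\Delta=\Delta_{n,0}+\Delta_n'$ separately.

A nonzero section in $H_{(0,\dots,0)}$ shows that $mL-\tau mE_{1,0}$ is linearly equivalent to an effective divisor on $Y_n$. So for $\tilde t(x)$ outside that divisor,
\begin{equation}\label{E:zero}
h_{\Delta_{n,0}}(\tilde x)\le\frac e\tau\,h_A(x)+O(1).
\end{equation}

By Proposition~\ref{P:integral}, the places outside $S$ contribute nothing to the height for $\Delta_n'$, when it is computed with the model $\widetilde\Delta_n'$. Since the multiset of the $\tilde x_i$ is Galois stable,
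\[
e\,h_{\Delta_n'}(\tilde x)=\sum_{v\in S}\sum_{i=1}^e\lambda_{\Delta_n',v}(\tilde x_i)+O(1).
\]
The $\Delta_{n,c}$ are disjoint, so for each $v$ and $i$ there is a $c_{v,i}$ with
\[
\lambda_{\Delta_n',v}(\tilde x_i)\le\lambda_{\Delta_{n,c_{v,i}},v}(\tilde x_i)+O(1).
\]
Passing to a subset whose tuples remain dense, we may assume that the $c_{v,i}$ are independent of $x$. Put $\theta_v(x)=\max_i\lambda_{\Delta_{n,c_{v,i}},v}(\tilde x_i)$. Then
\[
h_{\Delta'_n}(\tilde x)\le\sum_{v\in S}\theta_v(x)+O(1).
\]
At $v$, use the basis chosen for $\mathbf c=(c_{v,1},\dots,c_{v,e})$. At least $R/2$ of its members $s$ satisfy $\lambda_{s,v}(z(x))\ge\tau m\,\theta_v(x)-O(1)$, and the others have $\lambda_{s,v}$ bounded below. Theorem~\ref{T:subspace} and \eqref{E:Z} give
\[
\frac R2\,\tau m\sum_{v\in S}\theta_v(x)\le(R+1)\,m\,e\,h_A(x)+O(1)
\]
for $z(x)$ outside a proper closed subset of $Z$. Hence
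\begin{equation}\label{E:nonzero}
h_{\Delta_n'}(\tilde x)\le\frac{4e}\tau\,h_A(x)+O(1).
\end{equation}

Adding \eqref{E:zero} and \eqref{E:nonzero}, we get $h_\Delta(x)\le(5e/\tau)h_A(x)+O(1)$ for infinitely many $x\in\Xi$. Since $5e/\tau<\epsilon$, these points have bounded height. They also have bounded degree, contradicting Northcott's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:height}]
Suppose that the special points violating the inequality are dense in the given subvariety. Lift them to $U$; their degrees stay bounded. We have $h_D=\sum_\Delta h_\Delta+O(1)$, summed over the connected components $\Delta$ of the pullback of $D$. By Northcott's theorem, there are a $\Delta$ and an $\epsilon'>0$ such that the lifts with $h_\Delta>\epsilon'h_A$ are dense in an irreducible component $Y_0$ of the preimage. This component has full monodromy.

At such a lift $x$, the polynomial $P$ is not identically zero on $\mathcal N$, because $\Gamma$ is Zariski dense in $G$. So it gives a nonzero vector of $\WW_x\otimes\Q_\ell$, which is Galois invariant by Lemma~\ref{L:neat}. This contradicts Proposition~\ref{P:main}.
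\end{proof}

\section{Proofs of the non-density theorems}\label{S:applications}

\begin{proof}[Proof of Corollary~\ref{C:big}]
There are finitely many big sets $I$. For each, write $m_I\sum_{D\in I}D\sim A+E_I$ with $m_I\geq1$ and $E_I$ effective. Outside $\bigcup_IE_I$, we have $h_A\le m_I\sum_{D\in I}h_D+O(1)$.

Let $Y$ be a component of $\overline\Xi$ with full monodromy, not contained in $\bigcup_IE_I$. For some $I$, the points of $\Xi$ that are special for all $D\in I$ are dense in $Y$. Theorem~\ref{T:height} with small $\epsilon$ bounds $h_A$ on infinitely many of them, contradicting Northcott's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:picard}]
We may assume that the fibers have dimension $r\ge2$. Take $\VV=R^2f_*\Q_\ell(1)$, with the pairing $\langle u,u'\rangle=u\cdot u'\cdot H^{r-2}$, where $H$ is relatively ample. Let $b\in B_\jump$.

Some $\gamma\in\NS(\calX_b)$ is not fixed by $G$. Otherwise all of $\NS(\calX_b)_\Q$ would extend to flat classes on a finite \'etale cover of $B$. These would be algebraic on every complex fiber, by the theorem of the fixed part \cite[4.1]{De71} and the Lefschetz $(1,1)$ theorem, and $\rho$ would not jump at $b$. Put
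\[
P(X)=\langle X\gamma,X\gamma\rangle\qquad(X\in\g_b).
\]
An open subgroup of the Galois group fixes $\gamma$, and hence $P$.

Let $N$ be a logarithm around a component of type~III. The $G$-submodule generated by $\gamma$ contains a nontrivial irreducible submodule, so $N^2\sigma\gamma\ne0$ for some $\sigma\in G(\Q)$. The quotient $H^2(\calX_b(\C),\Q)/\ker N^2$ is the weight $4$ graded piece of the limit mixed Hodge structure. It has type $(2,2)$ and is polarized by $\pm\langle N^2u,u\rangle$ \cite[6.16]{Sc}, so this form is definite. Therefore
\[
P(\sigma^{-1}N\sigma)=-\langle N^2\sigma\gamma,\sigma\gamma\rangle\ne0.
\]
Thus $b$ is $D$-special of degree $2$ for every $D$ of type~III, and Corollary~\ref{C:big} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:surface}]
The jumping points in $B^{\le d}$ lie on finitely many curves. By \cite{CT}, on each curve all but finitely many points of degree at most $d$ have the Picard number of the generic fiber over that curve. When the Picard number does not jump, specialization is an isomorphism of N\'eron--Severi groups \cite[Proposition 3.6]{MP}, and it preserves intersection numbers.
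\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:toric}]
At a toric point, an open subgroup of the Galois group acts on $\g_b$ through a torus of inner automorphisms. Over $\overline\Q_\ell$ this torus fixes a Cartan subalgebra. So it fixes some $\gamma\in\g_b$ with nonzero component in every simple ideal. Let $P$ be the pairing with $\gamma$ under the Killing form. If $N\ne0$, its conjugacy class spans a nonzero ideal, on which $P$ is nonzero. Apply Corollary~\ref{C:big} with $j=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:abelian}]
Let $(V,\omega)$ be the rational Tate module at $b$, so that $\g_b=\mathfrak{sp}(V)$.

(b) If the Rosati involution is trivial, the endomorphism algebra is a product of totally real fields. Otherwise there is a nonzero endomorphism $\gamma$ lying in $\mathfrak{sp}(V)$. Take $P(X)=\tr(\gamma X)$. The conjugates of any $N\neq0$ span $\mathfrak{sp}(V)$, so Corollary~\ref{C:big} applies with $j=1$.

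(a) The Zariski closure $G_b$ of the Galois image is reductive \cite{Fa83}. Put $\h=\Lie(G_b\cap\Sp(V))$. If $\h=\g_b$, the Lie algebra of the Galois image contains $[\h,\h]=\g_b$. Its multiplier is the cyclotomic character, so the image is open. If $\h=0$, then $b$ is toric, and Theorem~\ref{T:toric} applies.

Assume now that $0\ne\h\ne\g_b$. The trace form is nondegenerate on $\h$. Let $p\colon\g_b\to\h$ be the orthogonal projection, and put $P(X)=\tr(p(X)X)$, which is Galois invariant. By Corollary~\ref{C:big}, it suffices to show that $P$ does not vanish on the class of an $N$ with $N^2=0$ and rank at least $2$.

Suppose that it does, and work over $\overline\Q_\ell$. For $u\in V$, define $n_u\in\g_b$ by $n_u(w)=\omega(u,w)u$. The closure of the class of $N$ contains $n_u+n_v$ whenever $\omega(u,v)=0$. Hence
\[
\tr(p(n_u)n_v)=\omega(v,p(n_u)v)
\]
vanishes whenever $\omega(u,v)=0$. This expression is symmetric and quadratic in each of $u$ and $v$, and $\omega(u,v)$ is an irreducible polynomial. So it is the product of $\omega(u,v)$ and a skew bilinear form, which we write as $-2\omega(\gamma u,v)$ with $\gamma$ self-adjoint. On the other hand,
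\[
\omega\bigl(v,(\gamma n_u+n_u\gamma)v\bigr)=-2\,\omega(u,v)\,\omega(\gamma u,v).
\]
Since the $n_u$ span $\g_b$, we get $p(X)=\gamma X+X\gamma$ for all $X$. Identifying $\g_b$ with $\Sym^2V$, the eigenvalues of $p$ are the sums $a+a'$ of two eigenvalues of $\gamma$, with $a=a'$ allowed. All these sums lie in $\{0,1\}$, which forces $\gamma$ to have a single eigenvalue. Then $p$ is $0$ or the identity, a contradiction.
\end{proof}

\section{Examples}\label{S:examples}

\subsection{Families of quadratic twists}

Fix distinct points $c_1,\dots,c_s\in\PP^1(K)$, with $s\ge3$, one of which is $\infty$. Let $B$ parametrize $k$-tuples $(a_1,\dots,a_k)$ of distinct points different from the $c_i$. Let $\Bbar$ be the fiber of $\overline M_{0,s+k}\to\overline M_{0,s}$ above $(c_1,\dots,c_s)$. It is smooth, with normal crossings boundary. For nonempty $J\subseteq\{1,\dots,k\}$, it has a boundary component $D_{J,i}$ along which the $a_\nu$ with $\nu\in J$ collide with $c_i$.

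\begin{lemma}\label{L:big}
If $2k-1\le r\le s$, then the set of $D_{\{\nu\},i}$ with $1\le\nu\le k$ and $1\le i\le r$ is big.
\end{lemma}

\begin{proof}
Let $H$ be the pullback of $\mathcal O(1,\dots,1)$ from $(\PP^1)^k$. Pulling back the divisors $a_\nu=c_i$ gives $rH\sim\sum_{i\le r}\sum_J|J|\,D_{J,i}$. Pulling back the diagonals $a_\nu=a_{\nu'}$, over all ordered pairs, shows that
\[
2(k-1)H-\sum_{i\le r}\sum_J|J|(|J|-1)\,D_{J,i}
\]
is effective up to linear equivalence. So $\sum_{\nu,i}D_{\{\nu\},i}$ is equivalent to $(r-2k+2)H$ plus an effective divisor.
\end{proof}

Let $\FF_0$ be a geometrically irreducible lisse sheaf of rank $2$ on $\PP^1\setminus\{c_1,\dots,c_s\}$, extending to an integral model. Let $\mathscr L_g$ be the quadratic Kummer sheaf of $g=\prod_\nu(t-a_\nu)$. The groups $H^1(\PP^1_{\Kbar},\iota_*(\FF_0\otimes\mathscr L_g))$ form a lisse sheaf $\VV$ on $B$, which also extends to a model.

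If we fix all the $a_\nu$ but one, $\VV$ restricts to Katz's middle convolution of $\FF$ with the quadratic character, where $\FF$ is $\FF_0$ twisted at the fixed $a_\nu$. We use two facts from \cite[2.8, 2.9, 3.3]{Ka96}.
\begin{enumerate}[\upshape(1)]
\item This restriction is absolutely irreducible.
\item At a finite point, its local monodromy modulo invariants is $-1$ times the local monodromy of $\FF$ modulo invariants.
\end{enumerate}
In particular its monodromy group is generated by local monodromies $\sigma$ with $\operatorname{rank}(\sigma-1)\le2$.

\begin{proof}[Proof of Theorem~\ref{T:twists}]
Let $\FF_0$ be the rational Tate module of $E$, which is irreducible because the $j$-invariant is nonconstant. Let $c_1,\dots,c_r$ be the given points of type $\mathrm I_n^*$. The stalk $V$ of $\VV$ carries a symmetric pairing. By (2), the monodromy around $D_{\{\nu\},i}$ for $i\le r$ is unipotent, with one Jordan block of size $3$ and the others of size $1$. So $N^2$ has rank $1$, and $\langle N^2u,u\rangle$ is a nonzero multiple of the square of a linear form.

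We claim that $G$ acts absolutely irreducibly on $V$. It suffices to prove this for the identity component of the monodromy group of a one-variable restriction. Its isotypic components are permuted transitively, by (1). Since $N^2$ has rank $1$, they are irreducible and of dimension at least $3$. An element $\sigma$ moving one of them would have $\operatorname{rank}(\sigma-1)\ge3$. So the generators preserve each component, and there is only one. In particular $G$ is semisimple, being irreducible and orthogonal.

Kummer theory embeds $E^g(\Kbar(t))\otimes\Q_\ell$ in $V$. So a point of infinite order gives a nonzero $\gamma\in V$ fixed by an open subgroup of the Galois group. By irreducibility, $P(X)=\langle X\gamma,X\gamma\rangle$ is not identically zero on the class of $N$. Apply Lemma~\ref{L:big} and Corollary~\ref{C:big}. Finally, $B\to\Aff^k$ is finite over a dense open subset, so passing from $g$ to its roots keeps degrees bounded and preserves non-density.
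\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:examples}(a)]
Let $\FF_0$ be the pushforward, under $t=x^2$, of the quadratic Kummer sheaf of $(x-1)q(x^2)$. It is irreducible because $1-x^2$ is not a square, and $\VV$ is the first cohomology of the given curves.

The local monodromy of $\FF$ is a reflection at $0$ and $1$, and is $-1$ at the roots of $q$ and at the fixed $a_\nu$. By (2), the convolution has transvections at $0$ and $1$, and unipotent monodromy with $N$ of rank $2$ at the other finite points. The Zariski closure of its monodromy group is therefore connected, irreducible and symplectic, and contains a transvection. Such a group is the full symplectic group \cite[Theorem 1.4]{Ka90}. Apply Lemma~\ref{L:big} to the roots of $q$.
\end{proof}

\subsection{Nets of plane curves}

\begin{proof}[Proof of Proposition~\ref{P:examples}(b)]
The net contains a Lefschetz pencil, so its monodromy is Zariski dense in the symplectic group \cite[5.10]{De74}. Its discriminant is a plane curve of degree $3(m-1)^2$. The singularities of the discriminant are nodes, coming from binodal members, and $12(m-1)(m-2)$ ordinary cusps \cite[Chs.~7 and 11]{EH}.

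Let $\Bbar$ be obtained by blowing up each node once and each cusp three times. The strict transform $D$ has toric rank $1$, and the exceptional curves $E_\alpha$ above the nodes have toric rank $2$. The centers above a cusp have multiplicities $2,1,1$, so
\[
\Bigl(D+2\sum E_\alpha\Bigr)^2=9(m-1)^4-72(m-1)(m-2).
\]
This is positive for $m\ge4$. An effective divisor with positive square on a surface is big.
\end{proof}

\section{Comparison with the $p$-adic approach}\label{S:limits}

The theorem of Maulik and Poonen concerns points of all degrees and needs no degeneration, but it gives smallness only in the $p$-adic topology. Theorem~\ref{T:picard} gives smallness in the Zariski topology, for points of bounded degree. Neither contains the other.

Our method has three limitations. First, it sees only divisors with infinite local monodromy. A node on a surface has monodromy of order $2$, so Theorem~\ref{T:picard} does not apply to the family of all smooth surfaces of a given degree in $\PP^3$.

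Second, the polynomial of Definition~\ref{D:special} need not exist. If $N$ is the logarithm of a symplectic transvection and $V=V_1\oplus V_2$, then every homogeneous polynomial of positive degree invariant under $\Sp(V_1)\times\Sp(V_2)$ vanishes on the class of $N$. This is why real multiplication and products remain in Theorem~\ref{T:abelian}(b).

Third, the exceptional set in Theorem~\ref{T:height} depends on $d$ and is ineffective. We also obtain no uniform bound on the index of the Galois image, as \cite{CT} does for curves.

\end{document}
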